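# The critical point of spread-out percolation in dimensions four, five and six

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the first correction to the mean-field value of the critical probability of range-$R$ bond percolation on $\mathbb Z^d$ for $d=4,5,6$. This proves a conjecture of van der Hofstad and Sakai for $d=5,6$ and a conjecture of Perkins and Zheng for $d=4$, with stronger error bounds than were conjectured. The proof uses neither the lace expansion nor superprocesses.

## 1. Introduction

Join $x,y\in\mathbb Z^d$ by an edge, and write $x\sim y$, if $0<\|x-y\|_\infty\le R$. Let $p_c$ be the critical probability of Bernoulli bond percolation on this graph. Put
$$V=(2R+1)^d-1,\qquad \beta=1/V,\qquad D(x)=\beta\,\mathbf 1_{\{x\sim0\}}.$$
Let $U$ be the uniform density on $[-1,1]^d$. We write $f^{*n}$ for convolution powers.

### Previous results

Penrose [P] proved that $Vp_c\to1$ as $R\to\infty$ for all $d\ge2$. For $d=2,3$, the difference $Vp_c-1$ has order $R^{1-d}$, by Frei and Perkins [FP] and Hong [H1]. For $d>6$, van der Hofstad and Sakai [HS] used the lace expansion to prove
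$$Vp_c=1+D^{*2}(0)+\frac12\sum_{n\ge3}(n+1)D^{*n}(0)+O(\beta^2).\tag{1.1}$$

They conjectured that (1.1) holds for $d=5,6$ with error $o(\beta)$. Equivalently,
$$R^d(Vp_c-1)\longrightarrow\theta_d:=U^{*2}(0)+\frac12\sum_{n\ge3}(n+1)U^{*n}(0).\tag{1.2}$$
For $d=4$ the series diverges. Perkins and Zheng conjectured (see [H2]) that in this case
$$\frac{R^4}{\log R}(Vp_c-1)\longrightarrow\frac9{2\pi^2}.\tag{1.3}$$

The best previous results are Hong's lower bounds [H2]. He proved that the lower limit in (1.3) is at least $9/(2\pi^2)$. For (1.2) he obtained the lower bound $\theta_d-\frac12\sum_{m\ge2}U^{*2m}(0)$, which is strictly less than the conjectured value. He also proved a super-Brownian limit for the associated epidemic [H3]. I know of no upper bound in these three dimensions beyond Penrose's.

### The new result

**Theorem 1.** *Let $R\to\infty$. If $d=4$, then*
$$Vp_c=1+\frac9{2\pi^2}\frac{\log R}{R^4}+O(R^{-4}).$$
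*If $d\ge5$, then*
$$Vp_c=1+D^{*2}(0)+\frac12\sum_{n\ge3}(n+1)D^{*n}(0)+\begin{cases}O(\beta^2\log(1/\beta)),&d=5,\\ O(\beta^2),&d\ge6.\end{cases}$$
*In particular, conjectures (1.2) and (1.3) are true.*

The cases $d=4,5,6$ are new. In dimension six, (1.1) holds with no loss in the error term. For $d>6$ we recover the result of [HS].

### Method and credit

Our method resembles an idea that Levit and Valesin [LV] use for the contact process with stirring, following Berezin and Mytnik. It also appears, for the long-range contact process, in [BDS, DP]. One compares the model with a branching process and subtracts the collisions between relatives that occur within a time window. The shift of the critical point is then a truncated expected number of random-walk collisions, whether that number converges or diverges logarithmically.

Here the analogue of the window is the mean cluster size $\chi$. Sections 3 and 4 compute the collision rate up to a quadratic error, for as long as the triangle diagram is small. In [LV], counting collisions gives only a lower bound on the critical point. To get the upper bound, Sections 5 and 6 show that adding $O(1/\chi)$ edges per vertex then creates an infinite cluster.

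The differential inequalities (2.6) go back to Aizenman and Newman [AN]. Duminil-Copin, Markar, Panis and Slade [DMPS] recently used them to replace the lace expansion for $d>6$. Continuity arguments with trigonometric weights are familiar from [BCHSS]. The exploration of blocks with sprinkling is in the spirit of [GM].

## 2. Preliminaries

Throughout, $d\ge4$ and $R$ is large. Constants $c,C$ depend only on $d$. We write $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$. The bare symbol $\int$ denotes integration over $[-\pi,\pi]^d$ against $dk/(2\pi)^d$.

Parametrize $p=p(t)=1-e^{-\beta t}\le\beta t$, and define $t_c$ by $p(t_c)=p_c$. We always take $t<t_c$, and a prime on a function denotes $d/dt$. Let $\mathcal C(x)$ be the cluster of $x$, and put
$$\mathcal C=\mathcal C(0),\qquad \tau(x,y)=\tau(y-x)=\mathbb P(x\leftrightarrow y),\qquad \chi=\mathbb E|\mathcal C|.$$
Let $\tau^A(x,y)$ be the probability that $x$ and $y$ are joined by an open path with no vertex in $A$.

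We use the following standard facts.

* **Sharpness** [AB, AN]. For $t<t_c$, $|\mathcal C|$ has an exponential tail, and $\chi\uparrow\infty$ as $t\uparrow t_c$. Consequently Russo's formula applies to any function $F$ of the open cluster of $0$ that is bounded by a polynomial in $|\mathcal C|$. It says that $\mathbb EF$ is continuously differentiable, with $(\mathbb EF)'=\beta\sum_e\mathbb E[F(\omega\cup e)-F(\omega)]$.
* **The BK inequality** [BK]. The probability that increasing events occur on disjoint sets of edges is at most the product of their probabilities.
* **Tree-graph bounds** [AN]. The probability that three (or four) given points are connected is at most a sum over trees with those leaves and one (or two) internal vertices of degree three. Each tree edge has weight $\tau$, and the internal vertices are summed over $\mathbb Z^d$.
* **Positivity** [AN]. We have $\hat\tau\ge0$.
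* **Random-walk bounds** [HS, Section 1.1]. For $k\in[-\pi,\pi]^d$ and $n\ge1$,
$$w(k):=1-\hat D(k)\ge c\min(1,R^2|k|^2),\qquad D^{*n}(0)\le C\beta n^{-d/2}.\tag{2.1}$$

For $x\ne y$, considering the first edge of a path gives $\tau(x,y)\le p\sum_{v\sim x}\tau(v,y)$. Since also $\tau\ge\mathbf 1_0$, it follows that
$$\chi\le1+pV\chi,\qquad \tau^{*j}\le\mathbf 1_0+jt\,D*\tau^{*j}\quad(j\ge1).\tag{2.2}$$
By BK,
$$\mathbb P(\text{some open self-avoiding path from $x$ to $y$ meets }A)\le\sum_{b\in A}\tau(x,b)\tau(b,y).\tag{2.3}$$
In particular, the right side bounds $\tau(x,y)-\tau^A(x,y)$. Conditioning on $\mathcal C(x)$, and then using (2.3) and the tree-graph bound, gives
$$\begin{aligned}0&\le\tau(x,u)\tau(v,y)-\mathbb P(x\leftrightarrow u,\ v\leftrightarrow y,\ u\nleftrightarrow v)\\&=\mathbb E\big[\mathbf 1_{\{x\leftrightarrow u\}}\big(\tau(v,y)-\tau^{\mathcal C(x)}(v,y)\big)\big]\\&\le\sum_{a,b}\tau(x,a)\tau(a,u)\tau(a,b)\tau(v,b)\tau(b,y).\end{aligned}\tag{2.4}$$

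Define $H(x)=\tau(x)\,(D*\tau^{*2})(x)$ and three versions of the triangle diagram:
$$\nabla=\sum_xH(x)=(D*\tau^{*3})(0),\qquad\Delta=\sup_x(D*\tau^{*3})(x),\qquad T=\int\hat D^2\hat\tau^3.$$
Since $T=(D^{*2}*\tau^{*3})(0)=\sup_x(D^{*2}*\tau^{*3})(x)$, (2.2) gives
$$\max(\beta,\nabla,T)\le\Delta\le\beta+3tT.\tag{2.5}$$

By Russo's formula, $\tau'(x)=\sum_{u,v}D(v-u)\mathbb P(0\leftrightarrow u,\,v\leftrightarrow x,\,u\nleftrightarrow v)$. Hence (2.4) gives
$$\tau'=\tau*D*\tau-E,\qquad0\le E\le\tau*H*\tau.\tag{2.6}$$
In particular, $t\mapsto\tau$ is continuously differentiable in $\ell^1$.

Define the *collision rate* $\Gamma=\chi^{-2}\sum_xE(x)$, and put $\zeta=1-1/\chi$. Then
$$\chi'=\chi^2(1-\Gamma),\qquad\zeta'=1-\Gamma,\qquad0\le\Gamma\le\nabla.\tag{2.7}$$
A branching process with mean offspring $t$ satisfies the same equations with $\Gamma=0$.

## 3. The collision rate

**Proposition 2.** *If $t\le2$, then $\nabla-C\Delta^2\le\Gamma\le\nabla$.*

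*Proof.* Only the lower bound remains. If $x\leftrightarrow y$, let $\mathrm{Cut}(x,y)$ be the set of vertices, including $x$ and $y$, that lie on every open path from $x$ to $y$. Otherwise let it be empty. Put $\pi(x,z,y)=\mathbb P(z\in\mathrm{Cut}(x,y))$.

**Step 1: cut vertices.** We claim that
$$0\le\tau(x,z)\tau(z,y)-\pi(x,z,y)\le t\sum_{a,b}\tau(x,a)\tau(a,z)\tau(a,b)(D*\tau)(b-z)\tau(b,y).$$
The first inequality is BK, and the difference vanishes if $z=y$.

Let $z\ne y$. For $v\sim z$, consider the event that $\{z,v\}$ is open and that, after its removal, $x\leftrightarrow z$, $v\leftrightarrow y$ and $z\nleftrightarrow v$. On this event, every open self-avoiding path from $x$ to $y$ steps from $z$ to $v$. These events are therefore disjoint, and
$$\pi(x,z,y)\ge p\sum_{v\sim z}\mathbb P(x\leftrightarrow z,\ v\leftrightarrow y,\ z\nleftrightarrow v).$$
The claim follows from $\tau(z,y)\le p\sum_{v\sim z}\tau(v,y)$ and (2.4).

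Summing the claim over $y$, or over $z$, gives
$$0\le\chi\tau(x,z)-\sum_y\pi(x,z,y)\le t\chi(\tau*H)(z-x),\tag{3.1}$$
$$\sum_z\pi(0,z,y)\ge\tau^{*2}(y)-t(\tau^{*2}*H)(y).\tag{3.2}$$

**Step 2: the three-point function.** Put $m(z)=\mathbb E[|\mathcal C|\mathbf 1_{\{z\in\mathcal C\}}]$. We claim that
$$0\le\chi\tau^{*2}(z)-m(z)\le3t\chi(\tau^{*2}*H)(z).\tag{3.3}$$
The first inequality is the tree-graph bound.

Say that $y$ *hangs from* $(x,v)$ if the edge $\{x,v\}$ is open and, after its removal, $x\in\mathrm{Cut}(0,z)$, $v\leftrightarrow y$ and $v\nleftrightarrow0$. In that case $y\in\mathcal C\setminus\mathrm{Cut}(0,z)$, and every open path from $y$ to $0$ first enters $\mathrm{Cut}(0,z)$ by the step from $v$ to $x$. So each $y$ hangs from at most one pair.

Count the cut vertices and the hanging vertices, and then use (2.3):
$$\begin{aligned}m(z)&\ge\sum_x\pi(0,x,z)+p\sum_x\sum_{v\sim x}\mathbb E\Big[\mathbf 1_{\{x\in\mathrm{Cut}(0,z)\}}\sum_y\tau^{\mathcal C}(v,y)\Big]\\&\ge(1+pV\chi)\sum_x\pi(0,x,z)-t\chi\sum_{x,b}(D*\tau)(b-x)\,\mathbb P(x\in\mathrm{Cut}(0,z),\,b\in\mathcal C).\end{aligned}$$
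On the last event, $b$ is attached to an open self-avoiding path from $0$ to $z$ at some vertex $a$, either before or after $x$. By BK, its probability is at most
$$\sum_a\big[\tau(0,a)\tau(a,x)\tau(x,z)+\tau(0,x)\tau(x,a)\tau(a,z)\big]\tau(a,b).$$
The subtracted term is thus at most $2t\chi(\tau^{*2}*H)(z)$. Now (2.2) and (3.2) give (3.3).

**Step 3: inclusion–exclusion.** By the identity in (2.4) and translation invariance,
$$\chi^2\Gamma=\sum_{v,y}D(v)\,\mathbb E\big[|\mathcal C|\,(\tau(v,y)-\tau^{\mathcal C}(v,y))\big].$$
For a fixed finite set $A$, the Bonferroni and BK inequalities give
$$\begin{aligned}\tau(v,y)-\tau^A(v,y)&\ge\mathbb P(\mathrm{Cut}(v,y)\cap A\neq\emptyset)\\&\ge\sum_{z\in A}\pi(v,z,y)-\sum_{\substack{z,z'\in A\\ z\ne z'}}\tau(v,z)\tau(z,z')\tau(z',y).\end{aligned}$$
For $z\ne z'$ we have $\tau(z,z')\le t(D*\tau)(z'-z)$. Hence $\chi^2\Gamma\ge S_1-S_2$, where
$$S_1=\sum_{v,z}D(v)m(z)\sum_y\pi(v,z,y),$$
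$$S_2=t\chi\sum_{z,z'}(D*\tau)(z)\,(D*\tau)(z'-z)\,\mathbb E\big[|\mathcal C|\mathbf 1_{\{z,z'\in\mathcal C\}}\big].$$
By (3.1) and (3.3),
$$S_1\ge\chi^2\big[\nabla-4t(D*\tau^{*3}*H)(0)\big]\ge\chi^2(\nabla-8\Delta^2).$$

By the four-point tree-graph bound, the expectation in $S_2$ is at most
$$\chi\sum_x\big[\tau^{*2}(x)\tau(z-x)\tau(z'-x)+\tau(x)\tau^{*2}(z-x)\tau(z'-x)+\tau(x)\tau(z-x)\tau^{*2}(z'-x)\big].$$
Put $\Phi=D*\tau^{*2}\le\Delta$. Summing with $y=z-x$ fixed, and using $\tau^{*2}\le\mathbf 1_0+4\Phi$, we obtain
$$S_2\le t\chi^2\sum_y\big[2H(y)(D*\tau^{*3})(y)+\Phi(y)^2\tau^{*2}(y)\big]\le2\chi^2\big(3\Delta^2+4\|\Phi\|_3^3\big).$$
Finally, $\Phi\le D+4D*\Phi$, so the Hausdorff–Young inequality gives
$$\|\Phi\|_3\le\beta^{2/3}+4\Big(\int|\hat D|^3\hat\tau^3\Big)^{2/3}\le5\Delta^{2/3}.$$
Thus $S_2\le C\chi^2\Delta^2$. ∎

## 4. Comparison with random walk

Let $G=\sum_{n\ge0}\zeta^nD^{*n}$. This is the random-walk Green function with the same total mass $\chi$ as $\tau$. Set
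$$\kappa=\max\big(3-\tfrac d2,\tfrac14\big),\qquad\eta=\beta\chi^\kappa,\qquad L=R\sqrt\chi.$$
Thus $\kappa=1$ for $d=4$, $\kappa=\frac12$ for $d=5$, and $\kappa=\frac14$ for $d\ge6$.

**Proposition 3.** *There is $\delta_0=\delta_0(d)\in(0,1]$ such that, whenever $\eta\le\delta_0$, we have $t\le2$ and*
$$\Delta\le C\eta\le\tfrac1{16},\qquad\sup_k|\hat\tau(k)-\hat G(k)|\le C\eta\chi,\qquad\sum_x|x|^2\tau(x)\le CL^2\chi.$$

*Proof.* Put
$$\phi=\frac{\hat\tau}\chi\in[0,1],\qquad\phi_0=\frac{\hat G}\chi=\frac1{1+(\chi-1)w},\qquad a=\frac\kappa{48}.$$
Suppose that, throughout an interval $[0,t_1]$,
$$\eta\le1,\qquad\Delta\le\tfrac1{16},\qquad\sup_k|\phi-\phi_0|\le a.\tag{4.1}$$
We show that then $\Delta\le C\eta$ and $\sup_k|\phi-\phi_0|\le C\eta$ on that interval, and we obtain the other assertions along the way.

This suffices. The three quantities in (4.1) are continuous in $t$, and at $t=0$ they equal $\beta,\beta,0$. If $\delta_0$ is small, the improved bounds prevent equality in (4.1) for as long as $\eta\le\delta_0$.

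Under (4.1), $\zeta'\ge\frac12$ and $\zeta<1$, so $t\le2$. We use the time variable $s=\log\chi$ and denote $d/ds$ by a dot. Note that $ds/dt=\chi(1-\Gamma)\ge\chi/2$.

**Two tools.** Outside the set $\{k:(\chi-1)w(k)\le1/a\}$ we have $\hat\tau\le2a\chi$. By (2.1), there is a constant $\chi_0$ such that this set has measure at most $C\beta\chi^{-d/2}$ when $\chi>\chi_0$. Put $\alpha=2a+\mathbf 1_{\{\chi\le\chi_0\}}$. Then every function $\psi\ge0$ satisfies
$$\int\psi\hat\tau\le\chi\Big(\alpha\int\psi+C\beta\chi^{-d/2}\sup\psi\Big).\tag{4.2}$$
Also, $\exp(\int_{s_1}^{s}12\alpha)\le Ce^{\kappa(s-s_1)/2}$ and $\eta=\beta e^{\kappa s}$. So for $X\ge0$ and nondecreasing $\rho\ge0$, Gronwall's lemma gives
$$\dot X\le12\alpha X+C\eta\rho\quad\Longrightarrow\quad X\le C\chi^{\kappa/2}X(0)+C\eta\rho.\tag{4.3}$$

**Step 1: the triangle.** By (2.6), $T'\le3\int\hat D^2\hat\tau^4$. Applying (4.2) with $\psi=\hat D^2\hat\tau^3$ gives $\dot T\le6\alpha T+C\eta$. Since $T(0)=\beta$, (4.3) and (2.5) give $\Delta\le C\eta$.

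**Step 2: small frequencies.** Fix $k\ne0$ and put $\rho=\min(1,\chi w(k))$. Then $\rho$ is nondecreasing in $s$, and $w\le2\rho$. From (2.6) and (2.7),
$$(1-\Gamma)\dot\phi=\hat D\phi^2-\phi-\Gamma(1-\phi)+r,\qquad r:=\frac{\hat E(0)-\hat E(k)}{\chi^2}\ge0.\tag{4.4}$$
Moreover,
$$0\le\phi-\hat D\phi^2=\phi(1-\phi)+w\phi^2\le(1-\phi)+w.\tag{4.5}$$
Hence $\frac d{ds}(1-\phi)\le(1+4\Gamma)(1-\phi)+2w$. Initially $\phi=1$, and $\int_0^s\Gamma\le C$ by Step 1. Therefore
$$1-\phi\le C\rho.\tag{4.6}$$
Dividing by $|k|^2$ and letting $k\to0$ along the axes gives $\sum_x|x|^2\tau(x)\le CL^2\chi$.

**Step 3: a bound on $r$.** The function $\sigma(x)=|1-e^{ik\cdot x}|$ is even and subadditive, and $\sigma(x)^2=2(1-\cos k\cdot x)$. Put $g=\sigma\tau$ and $h=\sigma D$. Subadditivity gives
$$\sigma\cdot(\tau*D*\tau)\le2\,g*D*\tau+h*\tau^{*2}.\tag{4.7}$$
By Cauchy–Schwarz, $\|g\|_1^2\le2\chi^2(1-\phi)\le C\chi^2\rho$ and $\|h\|_1^2\le2w$. Also $\|h\|_2^2=2\beta w$. So (2.2) gives
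$$\int\hat h^2\hat\tau^3=(h*h*\tau^{*3})(0)\le\|h\|_2^2+3t\Delta\|h\|_1^2\le C\eta\rho.$$

Let $W=(g*g*\tau)(0)=\int\hat g^2\hat\tau$. By (2.6) and (4.7),
$$W'\le5\int\hat g^2\hat D\hat\tau^2+2\int\hat g\hat h\hat\tau^3\le6\int\hat g^2\hat\tau^2+\chi\int\hat h^2\hat\tau^3.$$
Apply (4.2) with $\psi=\hat g^2\hat\tau\le C\chi^3\rho$. This gives $\dot W\le12\alpha W+C\eta\rho$. Since $W(0)=0$, (4.3) gives $W\le C\eta\rho$.

Using (4.7) again,
$$\sum_x\sigma^2H\le2\int\hat g^2\hat D\hat\tau+\int\hat g\hat h\hat\tau^2\le3W+\int\hat h^2\hat\tau^3\le C\eta\rho.$$
Now use (2.6) and $\sigma(x+y+z)^2\le3(\sigma(x)^2+\sigma(y)^2+\sigma(z)^2)$ to get
$$r=\frac1{2\chi^2}\sum_x\sigma^2E\le6(1-\phi)\nabla+\frac32\sum_x\sigma^2H\le C\eta\rho.$$

**Step 4: comparison of the two flows.** By (4.4)–(4.6) and Step 3,
$$\dot\phi=\hat D\phi^2-\phi+O(\eta\rho).$$
Direct differentiation gives $\dot\phi_0=\hat D\phi_0^2-\phi_0$. So $y=\phi-\phi_0$ satisfies $y(0)=0$ and
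$$\dot y=\big[\hat D(\phi+\phi_0)-1\big]y+O(\eta\rho).$$
The bracket is always at most $1$. It is negative when $\chi w\ge6$, since then $\phi_0\le\frac15$ and $\phi\le\frac15+a$. The exponential of its integral over $[s_1,s]$ is therefore at most $6/\rho(s_1)$. Hence
$$|y(s)|\le C\int_0^s\eta(s_1)\,ds_1\le C\eta(s),$$
uniformly in $k\neq0$. At $k=0$ we have $y=0$. ∎

We can now express $t$ through a random-walk collision count, truncated at time scale $\chi$:
$$J(\zeta)=\frac12\sum_{n\ge2}(n+1)\zeta^nD^{*n}(0).$$

**Proposition 4.** *If $\eta\le\delta_0$, then*
$$t=1-\frac1\chi+J(\zeta)+O\Big(\beta^2\int_1^\chi y^{2\kappa-2}\,dy\Big).$$

*Proof.* Expanding in powers of $\zeta$ gives $dJ/d\zeta=\int\hat D\hat G^3$. Call this quantity $\nabla_0$. By (2.1),
$$\int\hat D^2\hat G^3=\sum_{n\ge0}\binom{n+2}2\zeta^nD^{*(n+2)}(0)\le C\beta\sum_{n\ge0}(n+1)^{\kappa-1}\zeta^n\le C\eta.$$
By (2.6) and (2.7),
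$$\nabla'=3\int\hat D^2\hat\tau^4-3(D*\tau^{*2}*E)(0),\qquad\nabla_0'=3(1-\Gamma)\int\hat D^2\hat G^4.$$
Proposition 3 bounds the three contributions to the difference:
$$0\le(D*\tau^{*2}*E)(0)\le(D*\tau^{*4}*H)(0)\le\chi\Delta\nabla\le C\chi\eta^2,$$
$$\Gamma\int\hat D^2\hat G^4\le C\chi\eta^2,$$
$$\int\hat D^2|\hat\tau^4-\hat G^4|\le C\eta\chi\int\hat D^2(\hat\tau^3+\hat G^3)\le C\chi\eta^2.$$
Thus $|\frac d{ds}(\nabla-\nabla_0)|\le C\eta^2$. Both $\nabla$ and $\nabla_0$ vanish at $s=0$, so $|\nabla-\nabla_0|\le C\eta^2$.

Proposition 2 now gives
$$\frac{dt}{d\zeta}=\frac1{1-\Gamma}=1+\frac{dJ}{d\zeta}+O(\eta^2).$$
Integrate, using $d\zeta=\chi^{-2}d\chi$. ∎

## 5. Two geometric estimates

For a path $\gamma$, let $\operatorname{rad}\gamma$ be the largest Euclidean distance from its first vertex to any of its vertices. Let $Z_x$ be the maximum of $(\operatorname{rad}\gamma)^3$ over open self-avoiding paths from $0$ to $x$. Throughout, an empty maximum is $0$.

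**Lemma 5.** *If $\eta\le\delta_0$, then $\sum_x\mathbb EZ_x\le CL^3\chi$.*

*Proof.* Put $Y=\chi^{-1}\sum_x\mathbb EZ_x$. A self-avoiding path from $0$ to $x$ that is created by opening an edge $e$ consists of three parts: an open path $\gamma_1$ from $0$ to $u$, an orientation $(u,v)$ of $e$, and a disjoint open path $\gamma_2$ from $v$ to $x$. Its radius is at most
$$\max\big(\operatorname{rad}\gamma_1,\ |u|+\sqrt dR+\operatorname{rad}\gamma_2\big).$$
Both entries are at least $|u|$. So the cube of the radius is at most
$$(\operatorname{rad}\gamma_1)^3+\psi_u(\operatorname{rad}\gamma_2),\qquad\psi_u(r):=(|u|+\sqrt dR+r)^3-|u|^3.$$

Maximize each of the two terms over disjoint open self-avoiding pairs $(\gamma_1,\gamma_2)$. Apply BK to the event that such a maximum exceeds a given level, and integrate over levels. Russo's formula then gives
$$(\chi Y)'\le\sum_{u,v,x}D(v-u)\Big(\mathbb E[Z_u]\,\tau(v,x)+\tau(u)\,\mathbb E\big[\psi_u(Z_{x-v}^{1/3})\mathbf 1_{\{0\leftrightarrow x-v\}}\big]\Big).$$
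The function $\psi_u(r)$ is only quadratic in $|u|$. The second-moment bound in Proposition 3, the inequality $R\le L$ and Young's inequality give
$$\chi^{-1}\sum_u\tau(u)\psi_u(r)\le r^3+C(Lr^2+L^2r+L^3)\le\tfrac54r^3+CL^3.$$
Hence $(\chi Y)'\le\chi^2(\frac94Y+CL^3)$. By (2.7) and $\Gamma\le\frac1{16}$,
$$\dot Y\le\frac{5/4+\Gamma}{1-\Gamma}\,Y+CL^3\le\tfrac75Y+CR^3e^{3s/2}.$$
Since $Y(0)=0$ and $\frac75<\frac32$, we get $Y\le CL^3$. ∎

For $\delta\in(0,\delta_0]$ and large $R$, let $t_\delta<t_c$ be the parameter at which $\eta=\delta$. There $\chi=(\delta/\beta)^{1/\kappa}$, which tends to infinity with $R$.

Let $f=D*\tau/\chi$, a symmetric probability distribution. Identify $\mathbb Z^2$ with $\mathbb Z^2\times\{0\}^{d-2}$. For $j\in\mathbb Z^2$ and an integer $\ell$, put
$$B_j=\mathbb Z^d\cap L\big(j+[0,1)^d\big),\qquad Q_j=\mathbb Z^d\cap L\big(j+[-\ell,\ell]^d\big).$$

**Lemma 6.** *There are $c_0>0$, $\delta_1\in(0,\delta_0]$ and $\ell\ge4$, depending only on $d$, with the following property. Let $\delta\le\delta_1$, $R\ge R_0(\delta)$ and $t=t_\delta$. If $i,j$ are nearest neighbours in $\mathbb Z^2$ and $a\in B_i$, then*
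$$\sum_yD(y-a)\sum_{x\in B_j}\tau^{Q_j^c}(y,x)\ge c_0\chi.$$

*Proof.* By Proposition 3, $|\hat f-\hat D\phi_0|\le C\delta$ everywhere. For fixed $\delta$ and $k\in\mathbb R^d$,
$$(\hat D\phi_0)(k/L)\longrightarrow(1+|k|^2/6)^{-1}\qquad(R\to\infty).$$
The limit is the characteristic function of a random vector $\xi$ whose law is an exponential mixture of centred Gaussians. In particular, $\xi$ has full support.

Fix a nonzero smooth function $\psi$ with values in $[0,1]$ and support in $(0,1)^d$. Fourier inversion and dominated convergence give
$$\sup_{v\in\mathbb R^d}\Big|\sum_xf(x)\psi(x/L+v)-\mathbb E\psi(\xi+v)\Big|\le C\delta+o(1).$$
Define $3c_0=\min_{v\in[-2,2]^d}\mathbb E\psi(\xi+v)>0$, and take $v=a/L-j$. For small $\delta$ and large $R$ we obtain $\sum_{x\in B_j}f(x-a)\ge2c_0$. So the sum in the statement, with $\tau$ in place of $\tau^{Q_j^c}$, is at least $2c_0\chi$.

A path that starts at some $y\sim a$ and leaves $Q_j$ has radius at least $(\ell-3)L$. By Lemma 5 and Markov's inequality, restricting to paths in $Q_j$ lowers the sum by at most $C\chi(\ell-3)^{-3}$. This is at most $c_0\chi$ for large $\ell$. ∎

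## 6. Sprinkling creates an infinite cluster

**Proposition 7.** *There are $\delta\in(0,\delta_0]$ and $K<\infty$, depending only on $d$, such that for large $R$,*
$$p_c\le p(t_\delta)+\frac{4K\beta}{\chi(t_\delta)}.$$

*Proof.* Take $c_0$ and $\ell$ from Lemma 6, and put $K=3/c_0$ and $b=2\ell+1$. We call points of $\mathbb Z^2$ *sites* and measure their distances in the supremum norm. The boxes $Q_j$ and $Q_l$ are disjoint when $j$ and $l$ are at distance at least $b$.

We will choose $M$ large, then $\delta\le\delta_1$ small, and then $R$ large. Work at $t=t_\delta$ and put
$$n=\lceil M\chi^2\rceil,\qquad q=K\beta/\chi.$$
Let $\omega$ be percolation with parameter $p=p(t)$. Take four further independent percolations with parameter $q$, indexed by the four unit vectors of $\mathbb Z^2$. The union of all five is a percolation with parameter at most $p+4q$. It suffices to show that this union has an infinite cluster with positive probability.

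We measure the interference between finite sets by
$$I_m(A,A')=\sum_{x\in A}\sum_{y\in A'}f^{*m}(x-y).$$
By Proposition 3 and the definition of $\Delta$, for all $m\ge1$,
$$f^{*m}\le f^{*m}*\tau^{*2}\le C\delta/\chi,\qquad f^{*(m+2)}\le C\delta/\chi^3.\tag{6.1}$$

**Step 1: one generation.** Let $i,j$ be nearest-neighbour sites. Let $X\subset\mathbb Z^d$ be finite, and let $A\subset X\cap B_i$ have $n$ elements.

Open the edges from $A$ to $Q_j\setminus X$ independently with probability $q$, and call them *source edges*. Open the edges inside $Q_j\setminus X$ independently with probability $p$. Let $N$ be the set of vertices of $Q_j\setminus X$ joined to $A$ by these open edges.

Put $F=Kf*\mathbf 1_A$, so that $\sum_xF(x)=Kn$. We claim that
$$\mathbb P(x\in N)\le F(x),\tag{6.2}$$
$$\mathbb P(x,y\in N)\le\mathbb P(x\in N)\mathbb P(y\in N)+\sum_zF(z)\tau(z,x)\tau(z,y),\tag{6.3}$$
$$\mathbb E|N\cap B_j|\ge3n-K\chi I_1(A,X\cap Q_j)-K^2\chi I_2(A,A).\tag{6.4}$$

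Let $\nu_x$ count the open source edges $(a,y)$ for which $y$ is joined to $x$ within $Q_j\setminus X$. Then $x\in N$ exactly when $\nu_x\ge1$, and
$$\mathbb E\nu_x=\frac K\chi\sum_{a\in A}\sum_yD(y-a)\,\tau^{Q_j^c\cup X}(y,x)\le F(x).$$
This proves (6.2).

For (6.3), contract $A$ to a single vertex. If $x,y\in N$, there are two possibilities. Either $x$ and $y$ have edge-disjoint open paths to $A$, or some $z\in Q_j\setminus X$ has edge-disjoint open paths to $A$, $x$ and $y$, the last two within $Q_j\setminus X$. Apply BK and (6.2).

For (6.4), note that (2.3) gives
$$\tau^{Q_j^c\cup X}(y,x)\ge\tau^{Q_j^c}(y,x)-\sum_{z\in X\cap Q_j}\tau(y,z)\tau(z,x).$$
So Lemma 6 yields $\sum_{x\in B_j}\mathbb E\nu_x\ge3n-K\chi I_1(A,X\cap Q_j)$. By the tree-graph bound,
$$\sum_x\mathbb E[\nu_x(\nu_x-1)]\le\sum_{x,z}F(z)^2\tau(z,x)=K^2\chi I_2(A,A).$$
Now use $\mathbf 1_{\{\nu\ge1\}}\ge\nu-\nu(\nu-1)$.

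**Step 2: the exploration.** We test sites one at a time, each at most once. A tested site $j$ receives a set $N_j\subset Q_j$. It is *good* if the following three conditions hold, and *bad* otherwise.

* **(G1)** $|N_j\cap B_j|\ge n$ and $|N_j|\le Mn$.
* **(G2)** $I_1(N_j,N_l)\le\delta^{1/3}n/\chi$ for $l=j$ and for every previously tested $l$ within distance $b$ of $j$.
* **(G3)** $I_2(N_j,N_l)\le\delta^{2/3}n/\chi$ for $l=j$ and for every previously tested $l$ within distance $b+1$ of $j$.

For each good $j$, choose an $n$-element set $A_j\subset N_j\cap B_j$ by a fixed rule. Since $I_m$ is symmetric, the inequalities in (G2) and (G3) hold for every pair of good sites within the stated distances, in whichever order they were tested.

To start, note that $|B_0|\ge L^d\ge c\chi^3/\delta$, which exceeds $n$ for large $R$. By (6.1), a uniformly chosen $n$-element subset $A$ of $B_0$ satisfies
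$$\mathbb EI_m(A,A)\le nf^{*m}(0)+n^2/|B_0|\le CM\delta n/\chi\qquad(m=1,2).$$
For small $\delta$ we can therefore fix a deterministic set $N_0=A_0$ that makes the site $0$ good. We regard $0$ as tested.

An untested site $j$ is *eligible* if it has a good nearest neighbour $i$ and no bad site lies within distance $b+1$ of $j$. While an eligible site exists, choose such a pair $(i,j)$ by a fixed rule. Let $X$ be the union of all the sets $N_l$ defined so far. Define $N_j$ as in Step 1 with $A=A_i$, using $\omega$ inside $Q_j\setminus X$ and the percolation indexed by $j-i$ for the source edges.

A test reveals its source edges, and those $\omega$-edges inside $Q_j\setminus X$ that touch $N_j$. Thus $\omega$-edges with both ends outside the current set $X$ are always unrevealed. The source edges are also new, because the sets $A_i$ are disjoint subsets of $X$ and each is used at most once in each direction. Conditionally on the past, $N_j$ therefore has the law described in Step 1.

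**Step 3: a test rarely fails.** Condition on the past, and suppose that $j$ is tested from $i$. Write $A=A_i$ and $N=N_j$. All previously tested sites within distance $b+1$ of $j$ are good. Below, $C_M$ depends only on $d$ and $M$.

The set $X\cap Q_j$ is covered by the sets $N_l$ with $l$ within distance $b-1$ of $j$. These sites are within distance $b$ of $i$. Hence
$$I_1(A,X\cap Q_j)\le(2b)^2\delta^{1/3}n/\chi,\qquad I_2(A,A)\le\delta^{2/3}n/\chi.$$
For small $\delta$, (6.4) gives $\mathbb E|N\cap B_j|\ge2n$. By (6.3), $\operatorname{Var}|N\cap B_j|\le Kn\chi^2$, and by (6.2), $\mathbb E|N|\le Kn$. The Chebyshev and Markov inequalities show that (G1) fails with probability at most $2K/M$.

A previously tested site $l$ within distance $b$ of $j$ is within distance $b+1$ of $i$. So (6.2) and (G3) give
$$\mathbb EI_1(N,N_l)\le KI_2(A,N_l)\le K\delta^{2/3}n/\chi.$$
For a previously tested site $l$ within distance $b+1$ of $j$, (6.1), (6.2) and (G1) give
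$$\mathbb EI_2(N,N_l)\le KI_3(A,N_l)\le CK\delta Mn^2/\chi^3\le C_M\delta n/\chi.$$
Finally, for $m=1,2$, (6.1)–(6.3) give
$$\mathbb EI_m(N,N)\le K^2I_{m+2}(A,A)+Kn\,(f^{*m}*\tau^{*2})(0)\le C_M\delta n/\chi.$$

By Markov's inequality, the conditional probability that $j$ is bad is at most
$$\varepsilon:=2K/M+C_M\delta^{1/3}.$$
We can make $\varepsilon$ as small as we like by choosing $M$ and then $\delta$. The integer $b$ does not depend on these choices.

**Step 4: a Peierls argument.** For any fixed finite set $S$ of sites,
$$\mathbb P(\text{every site of $S$ is eventually declared bad})\le\varepsilon^{|S|}.\tag{6.5}$$
Indeed, each of the successive tests that fall in $S$ fails with conditional probability at most $\varepsilon$.

Suppose that the exploration stops. The good sites then form a finite connected set containing $0$. Its outer boundary gives a dual circuit around $0$, of some length $m\ge4$, each edge of which separates a good site from a site that is not good. No site is eligible, so each of these outer sites lies within distance $b+1$ of a bad site.

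Given the circuit, we can select at least $c_bm$ of its outer sites at mutual distances greater than $2b+2$, where $c_b=1/(4(4b+5)^2)$. Their $(b+1)$-neighbourhoods are disjoint, and each contains a bad site. There are at most $m4^m$ circuits of length $m$ around $0$. So for small $\varepsilon$, (6.5) gives
$$\mathbb P(\text{the exploration stops})\le\sum_{m\ge4}m4^m\big((2b+3)^2\varepsilon\big)^{c_bm}<1.$$

If the exploration never stops, there are infinitely many good sites. Their sets $N_j$ are disjoint and nonempty, and every vertex in them is joined to the finite set $A_0$ in the union of the five percolations. That union therefore has an infinite cluster with positive probability. ∎

## 7. Proof of Theorem 1

Fix $\delta$ as in Proposition 7 and take $t=t_\delta$, so that $\chi=(\delta/\beta)^{1/\kappa}$. Since $t<t_c$ and $t\le2$, Proposition 7 gives
$$Vp_c=Vp(t)+O(1/\chi)=t-\tfrac12\beta t^2+O(\beta^2+1/\chi).\tag{7.1}$$
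The errors here and in Proposition 4 have the following sizes.

| Dimension | $1/\chi$ | $\beta^2\int_1^\chi y^{2\kappa-2}dy$ |
|---|---|---|
| $d=4$ | $O(\beta)$ | $O(\beta)$ |
| $d=5$ | $O(\beta^2)$ | $O(\beta^2\log(1/\beta))$ |
| $d\ge6$ | $O(\beta^4)$ | $O(\beta^2)$ |

**The case $d\ge5$.** By (2.1), $J(1)=O(\beta)$ and
$$0\le J(1)-J(\zeta)\le C\beta\sum_{n\ge1}n^{-3/2}\min(1,n/\chi)\le C\beta\chi^{-1/2}=O(\beta^2).$$
Proposition 4 gives $t=1+O(\beta)$. Together with (7.1), it also gives
$$Vp_c=1+J(1)-\beta/2$$
up to the error stated in the theorem. Since $D^{*2}(0)=\beta$,
$$J(1)-\frac\beta2=D^{*2}(0)+\frac12\sum_{n\ge3}(n+1)D^{*n}(0).$$
This proves the formula. For each $n\ge2$, Riemann sums give $R^dD^{*n}(0)\to U^{*n}(0)$. So (1.2) follows from (2.1) and dominated convergence.

**The case $d=4$.** Proposition 4 and (7.1) give $Vp_c=1+J(\zeta)+O(\beta)$. Summing the series,
$$2J(\zeta)=\int\big(\hat G^2-1-2\zeta\hat D\big),\qquad\hat G=\frac1{\chi^{-1}+\zeta w}.$$
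The integrand equals $\zeta^2\hat D^2(3-2\zeta\hat D)\hat G^2$. By (2.1), it is $O(\hat D^2)$ on $\{|k|>1/R\}$. That region therefore contributes $O(\beta)$.

On $\{|k|\le1/R\}$, Taylor's formula gives
$$\zeta w(k)=\mu|k|^2+O(R^4|k|^4),\qquad\mu:=\frac\zeta2\sum_xx_1^2D(x)=\frac{R^2}6\big(1+O(R^{-1})\big).$$
Both $\zeta w(k)$ and $\mu|k|^2$ are at least $cR^2|k|^2$ there. So the integrand equals
$$(\chi^{-1}+\mu|k|^2)^{-2}+O(R^{-2}|k|^{-2}),$$
and the error integrates to $O(R^{-4})$. The unit sphere in $\mathbb R^4$ has area $2\pi^2$, so
$$J(\zeta)=\frac12\cdot\frac{2\pi^2}{(2\pi)^4}\int_0^{1/R}\frac{r^3\,dr}{(\chi^{-1}+\mu r^2)^2}+O(R^{-4})=\frac{\log\chi}{32\pi^2\mu^2}+O(R^{-4}).$$
Finally, $\log\chi=\log(\delta V)=4\log R+O(1)$. Therefore
$$Vp_c=1+\frac9{2\pi^2}\frac{\log R}{R^4}+O(R^{-4}).\qquad∎$$

## References

[AB] M. Aizenman and D. J. Barsky, Sharpness of the phase transition in percolation models. *Comm. Math. Phys.* 108 (1987).

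[AN] M. Aizenman and C. M. Newman, Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.* 36 (1984).

[BK] J. van den Berg and H. Kesten, Inequalities with applications to percolation and reliability. *J. Appl. Probab.* 22 (1985).

[BCHSS] C. Borgs, J. Chayes, R. van der Hofstad, G. Slade and J. Spencer, Random subgraphs of finite graphs II. The lace expansion and the triangle condition. *Ann. Probab.* 33 (2005).

[BDS] M. Bramson, R. Durrett and G. Swindle, Statistical mechanics of crabgrass. *Ann. Probab.* 17 (1989).

[DMPS] H. Duminil-Copin, A. Markar, R. Panis and G. Slade, A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438.

[DP] R. Durrett and E. Perkins, Rescaled contact processes converge to super-Brownian motion in two or more dimensions. *Probab. Theory Related Fields* 114 (1999).

[FP] S. Frei and E. Perkins, A lower bound for $p_c$ in range-$R$ bond percolation in two and three dimensions. *Electron. J. Probab.* 21 (2016), no. 56.

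[GM] G. Grimmett and J. Marstrand, The supercritical phase of percolation is well behaved. *Proc. Roy. Soc. London Ser. A* 430 (1990).

[HS] R. van der Hofstad and A. Sakai, Critical points for spread-out self-avoiding walk, percolation and the contact process above the upper critical dimensions. *Probab. Theory Related Fields* 132 (2005). arXiv:math/0402050.

[H1] J. Hong, An upper bound for $p_c$ in range-$R$ bond percolation in two and three dimensions. *Ann. Inst. H. Poincaré Probab. Statist.* 59 (2023).

[H2] J. Hong, A lower bound for $p_c$ in range-$R$ bond percolation in four, five and six dimensions. arXiv:2307.01466.

[H3] J. Hong, Rescaled SIR epidemic processes converge to super-Brownian motion in four or more dimensions. arXiv:2309.08926.

[LV] A. Levit and D. Valesin, Improved asymptotic estimates for the contact process with stirring. arXiv preprint, September 2015.

[P] M. D. Penrose, On the spread-out limit for bond and continuum percolation. *Ann. Appl. Probab.* 3 (1993).
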